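\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1.0in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}

\title[]{Filtrations of Brownian Motion on Branched Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Isomorphism of filtrations, polyhedral complex, metric graph, spider martingale, universal cover}

\begin{document}

\begin{abstract}
Let $M$ be a space of any dimension glued from convex polyhedra, with at least three of them meeting along each facet. We classify the natural filtrations of Brownian motions on such spaces. Two of them are isomorphic if and only if the pointed universal covers are isometric, the faces of codimension two being removed. The same holds for all metric graphs with a branch point. If the isometries of the universal cover act freely, we show that the filtration has no automorphism other than the identity. For finite complexes of this kind with bounded cells, the filtration of the stationary process determines $M$ itself.
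\end{abstract}

\maketitle

\section{Introduction}

The filtration of Walsh's Brownian motion \cite{Walsh}, a diffusion on a union of rays, was studied by Barlow, Pitman and Yor in 1989 \cite{BPY}. They proved that all its martingales are stochastic integrals against one real Brownian motion, and asked whether some real Brownian motion generates it. Tsirelson \cite{Tsi97} showed that the answer is negative once there are three rays. His argument was simplified and extended by Barlow, \'Emery, Knight, Song and Yor \cite{BEKSY}. A non-Brownian filtration of a different nature was constructed in \cite{DFST}, and both lines of work are surveyed in \cite{Emery}.

By these results, Brownian motion on a branching space has a non-Brownian filtration. They leave open the problem of deciding when two such filtrations are isomorphic to \emph{each other}. The usual invariants are the martingale multiplicity \cite{DV}, the splitting multiplicity \cite{BPY,BEKSY} and cosiness \cite{Tsi97}. All of them are discrete, and we know of no earlier result that recovers a length from the filtration of a diffusion on a graph. In the absence of branching there is nothing to recover: Brownian motions on a line, on a circle and on an interval of any length have isomorphic filtrations. We will see that with branching the opposite is true, in every dimension.

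We work with \emph{branched complexes}. Such a space $M$ is glued from $d$-dimensional convex polyhedra, at least three along each facet, and the faces of codimension two or more, which Brownian motion does not visit, are left out (Definition~\ref{def:complex}). Examples come from metric graphs of minimal degree three, their products, thick Euclidean buildings, and the tree spaces of \cite{BHV}. Write $\F^{M,x}$ for the filtration of Brownian motion on $M$ started at $x$, and $(\tilde M,\tilde x)$ for the universal cover with a lift of $x$. An isomorphism of filtrations is an isomorphism of the terminal measure algebras that carries the $\sigma$-field at time $t$ onto the $\sigma$-field at time $t$, for every $t$. It is not required to respect the processes in any way.

Our main result, Theorem~\ref{thm:main}, solves the isomorphism problem for this class:
\begin{equation*}\label{eq:main}
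\F^{M,x}\cong\F^{M',y}\quad\Longleftrightarrow\quad(\tilde M,\tilde x)\text{ is isometric to }(\tilde M',\tilde y).\tag{$*$}
\end{equation*}
Thus the abstract filtration remembers the shape and size of every cell, the pattern in which the cells branch, and the starting point. It still does so after independent Brownian motions are added to it. In dimension one, Theorem~\ref{thm:graphs} extends the classification to graphs with arbitrary finite degrees.

We then consider complexes whose universal cover has no nontrivial isometry with a fixed point. For these, Theorem~\ref{thm:rigid} shows that every isomorphism of filtrations is induced by an isometry, so that $\F^{M,x}$ has a trivial automorphism group. Theorem~\ref{thm:stat} shows that if there are finitely many cells, all bounded, then the filtration of the stationary process determines $M$ and not only $\tilde M$. For example, it determines a finite simple graph with minimal degree at least three and distinct edge lengths. This may be compared with the spectral theorem of Gutkin and Smilansky \cite{GS} for rationally independent lengths.

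The proof of \eqref{eq:main} starts from Tsirelson's theorem, which forces two Brownian motions generating the same filtration to leave their cells at the same instant. We prove that this is possible only if the cells are congruent. To pass from one cell to the next, we count the choices made at the start of an excursion. That this number can be read at a last zero is the idea behind the splitting multiplicity of \cite{BPY}. The congruences are assembled by a version of the refinement procedure used for covers of graphs in \cite{Angluin,Leighton}.

Section 2 sets up the processes and collects the facts we need about branching. Section 3 recovers the cells from the filtration, and Section 4 recovers the universal cover. Section 5 treats automorphisms and stationary filtrations.

\section{Branched Complexes and their Brownian Motions}

For a process $Z$, we denote by $Z^t$ its path stopped at time $t$. Natural filtrations are always completed, and for the processes below they are then right-continuous. The letter $q$ stands for a rational time.

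\subsection{Branched complexes}

A \emph{cell} is a nonempty subset of $\R^d$, $d\ge1$, that is a finite intersection of open half-spaces and contains no line. It may be unbounded. Its \emph{facets} are the relative interiors of its $(d-1)$-dimensional faces. A \emph{congruence} is a Euclidean isometry taking one cell onto another.

Since a cell contains no line, the normals of its facets span $\R^d$. A congruence is therefore determined by the bijection it induces on facets. Hence there are only finitely many congruences between two cells, and likewise finitely many isometries between two facets.

\begin{definition}\label{def:complex}
Take a countable family of cells of the same dimension. Partition the set of all their facets into finite classes of at least three elements, and identify the facets in each class, by isometries, with a single polyhedron called a wall. The union $M$ of the cells and walls, with its length metric, is a branched complex if it is connected. The pages of a wall $W$ are the pairs $(C,F)$ where $F$ is a facet of the cell $C$ that is identified with $W$.
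\end{definition}

Two facets of one cell may belong to the same wall. Let $S_m$ be the union of $m$ half-lines with a common origin. A point of a wall with $m$ pages has a neighborhood isometric to a ball around the origin in the \emph{book} $\R^{d-1}\times S_m$. The walls are exactly the points where $M$ is not a manifold, so an isometry between branched complexes maps cells to cells by congruences.

The universal cover $\tilde M$ is again a branched complex. Consider the graph whose vertices are the cells and walls of $\tilde M$, with one edge for each page. Since cells and walls are contractible, this graph is a tree.

\subsection{Brownian motion}

A \emph{book Brownian motion} with $m\ge1$ pages, started at the origin, is a process $Z=(U,R,I)$ of the following form. The process $U$ is a Euclidean Brownian motion of finite dimension, possibly zero, and $R$ is an independent reflecting Brownian motion. Given $(U,R)$, the excursions of $R$ receive independent labels, uniform on $\{1,\dots,m\}$. Finally $I_t$ is the label of the current excursion, with $I_t=0$ if $R_t=0$. Thus $(R,I)$ is a Walsh Brownian motion, and $R(\mathbf 1_{\{I=i\}}-\mathbf 1_{\{I=j\}})$ is a martingale for $1\le i,j\le m$ (see \cite{BPY}).

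Brownian motion on $M$ is the continuous strong Markov process that moves as a Euclidean Brownian motion in the cells and as a book Brownian motion near the walls; see \cite{BK} for a construction on Euclidean simplicial complexes. It is symmetric with respect to the volume measure, and it is irreducible. \emph{We assume throughout that its lifetime is infinite.} This holds for graphs with edge lengths bounded below, and for their products. It also holds when there are finitely many cells, because the omitted faces have zero capacity.

The lift of Brownian motion to a covering space, from a given initial point, is Brownian motion on that space. A path and its lift determine each other on every interval $[0,t]$, so
\begin{equation}\label{eq:lift}
\F^{M,x}\cong\F^{\tilde M,\tilde x}.
\end{equation}

We use Tsirelson's theorem \cite{Tsi97} in the form given in \cite{BEKSY}.

\begin{lemma}\label{lem:spider}
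Let $N^1,\dots,N^m$, $m\ge3$, be bounded continuous non-negative processes starting at $0$ and adapted to the natural filtration of a finite-dimensional Brownian motion. Suppose that for $i\ne j$ we have $N^iN^j=0$, and $N^i-N^j$ is a martingale of this filtration. Then all the $N^i$ vanish identically.
\end{lemma}

The next lemma compares the pages of two books.

\begin{lemma}\label{lem:book}
Let $Z=(U,R,I)$ and $Z'=(U',R',I')$ be book Brownian motions with $m$ and $m'$ pages, started at the origin and defined on one probability space. Let $S>0$ be a random time and $E\subset\{1,\dots,m\}\times\{1,\dots,m'\}$. Suppose that for each $q>0$ there are Borel maps $F_q,G_q$ such that, almost surely on $\{q<S\}$,
$$R_q=R'_q,\qquad Z'_q=F_q(Z^q),\qquad Z_q=G_q((Z')^q),\qquad (I_q,I'_q)\in E.$$
Then $m=m'$, and $E$ contains the graph of a bijection.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. Let $\sigma$ be the first time that $R$ hits $\epsilon$, and let $g$ be the last zero of $R$ before $\sigma$. Let $A$ consist of $g$ and the values $Z_q$ for $q<g$, and put
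$$V_s=\big(U_{g+s}-U_g,\ R_{(g+s)\wedge\sigma}\big),\qquad s\ge0.$$
Define $\sigma',g',A'$ from $Z'$ in the same way. By Williams' decomposition \cite{Williams}, the part of $R$ between $g$ and $\sigma$ is a three-dimensional Bessel process run until it hits $\epsilon$, independent of the part before $g$. It follows that $A$, $I_\sigma$ and $V$ are independent, that $I_\sigma$ is uniform, and that the germ $\sigma$-field of $V$ at time $0$ is trivial.

Let $J$ be the upper limit, as $q\downarrow g$, of the label of $F_q(Z^q)$. For every $\delta>0$, this variable is measurable with respect to $\sigma(A,I_\sigma,V^\delta)$. For bounded Borel functions $a$ and $b$, independence and reverse martingale convergence give
$$\EE\big[a(A,I_\sigma)\,b(V)\,\big|\,A,I_\sigma,V^\delta\big]\longrightarrow a(A,I_\sigma)\,\EE[b(V)]\qquad\text{as }\delta\downarrow0.$$
So the intersection of these $\sigma$-fields is $\sigma(A,I_\sigma)$ up to null sets, and $J=\phi(A,I_\sigma)$ almost surely for some Borel map $\phi$.

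On $\{\sigma<S\}$ we have $\sigma'=\sigma$, $g'=g$ and $J=I'_{\sigma'}$. On the same event $A=\psi(A')$, where $\psi$ is the Borel map built from the $G_q$. Therefore, up to a null set,
$$\{I_\sigma=1,\ \sigma<S\}\subset\{I'_{\sigma'}=\phi(\psi(A'),1)\}.$$
Since $I'_{\sigma'}$ is uniform and independent of $A'$, we obtain
$$\frac1m-\PP[\sigma\ge S]\le\frac1{m'}.$$
Letting $\epsilon\to0$ gives $m'\le m$, and by symmetry $m=m'$.

The law of $(I_\sigma,I'_{\sigma'})$ has uniform marginals and gives $E$ a mass of at least $\PP[\sigma<S]$. Any limit point as $\epsilon\to0$ is a multiple of a doubly stochastic matrix supported on $E$. By Birkhoff's theorem, $E$ contains a permutation.
\end{proof}

\subsection{Matchings}

Fix branched complexes $M,M'$ of dimensions $d,d'$, and integers $k,k'\ge0$. Let $\B^k$ be the filtration of a $k$-dimensional Brownian motion, and let $\otimes$ denote the independent product of filtrations.

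\begin{definition}
A matching from $(x,y)\in M\times M'$ is a pair of processes $\bX=(X,\beta)$ and $\bY=(Y,\beta')$ on one probability space such that
\begin{enumerate}[(i)]
\item $X$ is a Brownian motion on $M$ started at $x$, and $\beta$ is a standard Brownian motion in $\R^k$ independent of $X$;
\item $Y$ is a Brownian motion on $M'$ started at $y$, and $\beta'$ is a standard Brownian motion in $\R^{k'}$ independent of $Y$;
\item $\bX$ and $\bY$ have the same natural filtration $(\F_t)_{t\ge0}$.
\end{enumerate}
We write $x\sim y$ if such a matching exists.
\end{definition}

An isomorphism of filtrations transports one generating process to the probability space of the other. Hence $x\sim y$ if and only if $\F^{M,x}\otimes\B^k\cong\F^{M',y}\otimes\B^{k'}$.

\begin{lemma}\label{lem:cond}
For any matching and any finite stopping time $T$, we have $X_T\sim Y_T$ almost surely.
\end{lemma}

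\begin{proof}
By (iii), there are Borel maps such that almost surely
\begin{equation}\label{eq:FG}
\bY_q=F_q(\bX^q),\qquad \bX_q=G_q(\bY^q)\qquad\text{for all }q.
\end{equation}
Take a regular conditional law of $(\bX,\bY)$ given $(T,\bX^T,\bY^T)$. For almost every value of the conditioning variable, \eqref{eq:FG} still holds. Shift both processes by $T$ and recenter $\beta$ and $\beta'$. By the strong Markov property, the shifted processes satisfy (i) and (ii) with initial points $X_T$ and $Y_T$. The time $T$ and the paths before it are now deterministic. Letting $q\uparrow T+t$ in \eqref{eq:FG}, we see that each shifted process at time $t$ is a function of the other one on $[0,t]$. This is (iii).
\end{proof}

\section{Recovering the Cells}

We first show that the filtration detects the walls.

\begin{prop}\label{prop:walls}
Suppose $x\sim y$. Then $x$ lies in a cell if and only if $y$ does. In that case $d+k=d'+k'$, and in every matching from $(x,y)$ the processes $X$ and $Y$ leave their initial cells at the same time $\tau<\infty$.
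\end{prop}

\begin{proof}
Let $x$ lie in a cell, and let $S_0$ be the exit time of $X$ from a small ball around $x$. Continue $\bX$ after $S_0$ with independent increments, to obtain a Brownian motion $B$ in $\R^{d+k}$. The filtrations $(\F_{t\wedge S_0})$ and $(\F^B_{t\wedge S_0})$ coincide, both being generated by the stopped path. Therefore every bounded $\F$-martingale stopped at $S_0$ is a martingale of the Brownian filtration $\F^B$.

Suppose that $y$ lies on a wall. Write $Y=(U',R',I')$ in a small book neighborhood of $y$, and let $S>0$ be the minimum of $S_0$ and the exit time from this neighborhood. The processes
$$N^j_t=R'_{t\wedge S}\mathbf 1_{\{I'_{t\wedge S}=j\}}$$
satisfy the assumptions of Lemma~\ref{lem:spider} and do not vanish. This is a contradiction, so $y$ lies in a cell. The converse follows by symmetry.

Now stop $\bY$ at $S_0$ or at its exit from a small ball, whichever comes first. It is then a stochastic integral against $B$. Before the stopping time, the integrand is a matrix with $d'+k'$ orthonormal rows of length $d+k$. So $d'+k'\le d+k$, and equality follows by symmetry.

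The exit times $\tau,\tau'$ from the two cells are finite, since each cell lies in a half-space. By Lemma~\ref{lem:cond} and the first assertion, both processes are on walls at time $\tau\wedge\tau'$. Hence $\tau=\tau'$.
\end{proof}

For a cell $C$ with exit time $\tau$, define
$$u_\lambda(x)=\EE_x[e^{-\lambda^2\tau/2}],\qquad x\in C,\ \lambda>0.$$
This function solves $\Delta u=\lambda^2u$, so it is real-analytic, and $u_\lambda<1$ on $C$. Let $\ell_1,\dots,\ell_p$ be the distances to the hyperplanes containing the facets. They are affine on $C$, and $\delta=\min_i\ell_i$ is the distance to $\partial C$. Since $\tau$ is the smallest of the hitting times of these hyperplanes,
\begin{equation}\label{eq:bounds}
e^{-\lambda\delta}\le u_\lambda\le p\,e^{-\lambda\delta}.
\end{equation}

\begin{lemma}\label{lem:rank}
There are $\lambda_1,\dots,\lambda_d$ such that the derivative of $\Phi=(u_{\lambda_1},\dots,u_{\lambda_d})$ is invertible almost everywhere on $C$.
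\end{lemma}

\begin{proof}
Let $r$ be the maximum over $x\in C$ of the dimension of the span of $\{\nabla u_\lambda(x):\lambda>0\}$. Choose $\Phi=(u_{\lambda_1},\dots,u_{\lambda_r})$ with rank $r$ at some point. By analyticity, it has rank $r$ on an open set $\Omega\subset C$ of full measure.

On $\Omega$, every $\nabla u_\lambda$ is in the row space of $D\Phi$. So every $u_\lambda$ is constant along smooth curves in the level sets of $\Phi|_\Omega$. By \eqref{eq:bounds} we have $\delta=-\lim_{\lambda\to\infty}\lambda^{-1}\log u_\lambda$, and hence $\delta$ is constant along these curves too.

For each $i$, we have $\delta=\ell_i$ on a nonempty open subset of $\Omega$. There the constant vector $\nabla\ell_i$ is orthogonal to $\ker D\Phi$, which means that
$$\nabla u_{\lambda_1}\wedge\dots\wedge\nabla u_{\lambda_r}\wedge\nabla\ell_i=0.$$
This identity is analytic, so it holds throughout $C$. At any point of $\Omega$, the row space of $D\Phi$ therefore contains all the normals $\nabla\ell_i$. They span $\R^d$, so $r=d$.
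\end{proof}

The following observation lets us ignore null sets of starting points.

\begin{lemma}\label{lem:null}
Let $C\subset M$ and $C'\subset M'$ be cells, $\C$ a set of congruences from $C$ to $C'$, and $N\subset C$ a null set. Suppose that whenever $x\in C\setminus N$, $y\in C'$ and $x\sim y$, some element of $\C$ maps $x$ to $y$. Then the same is true for all $x\in C$.
\end{lemma}

\begin{proof}
Take a matching from $(x,y)$. Almost surely, for all large $n$ we have $1/n<\tau$, $X_{1/n}\notin N$ and $X_{1/n}\sim Y_{1/n}$. Since $\C$ is finite, one $\iota\in\C$ satisfies $\iota X_{1/n}=Y_{1/n}$ for infinitely many $n$. By continuity $\iota x=y$.
\end{proof}

\begin{prop}\label{prop:cells}
Let $x\sim y$ lie in the cells $C$ and $C'$. Then $d=d'$, and there is a congruence $\iota:C\to C'$ with $\iota x=y$.
\end{prop}

\begin{proof}
By symmetry we may assume $d\ge d'$. Take $\Phi$ from Lemma~\ref{lem:rank}, and define $u'_\lambda$ and $\Phi'$ on $C'$ in the same way, with the same $\lambda_1,\dots,\lambda_d$. By Lemma~\ref{lem:null}, we may assume that $D\Phi(x)$ is invertible.

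Fix a matching from $(x,y)$. The two exit times agree by Proposition~\ref{prop:walls}. Computing the conditional Laplace transform of $\tau-t$ given $\F_t$ from $X$ and from $Y$, and using continuity, we get
\begin{equation}\label{eq:Phi}
\Phi(X_t)=\Phi'(Y_t),\qquad 0\le t<\tau.
\end{equation}
The derivatives at $t=0$ of the covariation matrices of the two sides give
$$D\Phi(x)D\Phi(x)^{\top}=D\Phi'(y)D\Phi'(y)^{\top}.$$
So $D\Phi'(y)$ has rank $d$. It follows that $d'=d$ and that $D\Phi'(y)$ is invertible.

Choose an open ball $O'$ around $y$ such that $\Phi'$ is a diffeomorphism on a neighborhood of its closure in $C'$. Then choose an open ball $O\subset C$ around $x$ with $\Phi(O)\subset\Phi'(O')$. By \eqref{eq:Phi} and injectivity, $Y$ cannot reach $\partial O'$ before $X$ leaves $O$. Until then
$$Y_t=\varphi(X_t),\qquad \varphi=(\Phi'|_{O'})^{-1}\circ\Phi.$$
Both processes are Brownian motions, so $D\varphi\,D\varphi^{\top}$ is the identity along the path of $X$. With positive probability, $X$ visits any given nonempty open subset of $O$ before leaving $O$. Hence $D\varphi$ is orthogonal on all of $O$, and $\varphi$ is the restriction of a Euclidean isometry $\iota$ with $\iota x=y$.

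It remains to show that $\iota C=C'$. With $\lambda=\lambda_1$, we have $u_\lambda=u'_\lambda\circ\iota$ on $O$, and by analyticity on the convex set $C\cap\iota^{-1}C'$. Suppose that $C\not\subset\iota^{-1}C'$. Then some segment in $C$ starting at $x$ has a first point $z$ outside $\iota^{-1}C'$. By \eqref{eq:bounds}, $u'_\lambda\circ\iota$ tends to $1$ as we approach $z$ along the segment, whereas $u_\lambda(z)<1$. This contradiction proves $C\subset\iota^{-1}C'$, and the reverse inclusion is proved in the same way.
\end{proof}

\section{Recovering the Universal Cover}

The congruence relating $X_t$ to $Y_t$ may change with $t$, both at the walls and on the mirrors of a symmetric cell. So we cannot simply continue it along a path. Instead we sort congruences by how far they can be extended.

Assume $d=d'$, and consider all the cells and walls of the disjoint union $M\sqcup M'$. A congruence that takes a page $(C,F)$ of $W$ to a page $(C',F')$ of $W'$ \emph{induces} an isometry $W\to W'$. Let $\C_0$ be the set of all congruences between cells, and define inductively:
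\begin{enumerate}[(i)]
\item $\W_n$ is the set of isometries $\omega:W\to W'$ between walls for which there is a bijection from the pages of $W$ to those of $W'$, such that each page is taken to its image by an element of $\C_n$ inducing $\omega$;
\item $\C_{n+1}$ is the set of congruences that induce an element of $\W_n$ on every facet.
\end{enumerate}
By induction, these sets decrease with $n$, contain the identity maps, and are closed under inverses and compositions. Put $\C_\infty=\bigcap_n\C_n$. We will prove the following statement for every $n$:
\begin{equation}\label{eq:Pn}
\text{if $x\sim y$ lie in cells, then $\iota x=y$ for some $\iota\in\C_n$.}\tag{I$_n$}
\end{equation}

Call a point of a wall $W$ \emph{generic} if no isometry of $W$ onto itself fixes it, except the identity. The other points lie in finitely many proper affine subspaces of $W$. When $d=1$, every wall is a generic point.

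\begin{lemma}\label{lem:wallstep}
Assume \eqref{eq:Pn}. If $w\sim w'$ lie on walls and $w$ is generic, then $\omega w=w'$ for some $\omega\in\W_n$.
\end{lemma}

\begin{proof}
Let $(C_i,F_i)$ and $(C'_j,F'_j)$ be the pages of the two walls, and let $w_i\in F_i$ and $w'_j\in F'_j$ represent $w$ and $w'$. There are finitely many congruences among these cells. So we can choose $r>0$ such that the balls of radius $r$ around $w$ and $w'$ are book neighborhoods, and
\begin{equation}\label{eq:gap}
\text{every congruence $\iota:C_i\to C'_j$ with $|\iota w_i-w'_j|<2r$ satisfies $\iota w_i=w'_j$.}
\end{equation}
Let $E$ be the set of pairs $(i,j)$ for which some $\iota:C_i\to C'_j$ in $\C_n$ maps $w_i$ to $w'_j$. Such a congruence maps $F_i$ onto $F'_j$.

Take a matching from $(w,w')$. Read $\bX$ and $\bY$ in the book coordinates, counting $\beta$ and $\beta'$ as part of the Euclidean components. Continue each process independently after $X$, respectively $Y$, leaves its ball. This gives book Brownian motions $Z$ and $Z'$. Let $S$ be the smaller of the two exit times.

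For $0<q<S$, the points $X_q\sim Y_q$ almost surely lie in cells, so an element of $\C_n$ maps one to the other. By \eqref{eq:gap}, it maps $w_{I_q}$ to $w'_{I'_q}$. Hence $(I_q,I'_q)\in E$ and $R_q=R'_q$. Together with \eqref{eq:FG}, these are the assumptions of Lemma~\ref{lem:book}, so $E$ contains a bijection. Each congruence realizing this bijection induces an isometry of the walls taking $w$ to $w'$. Since $w$ is generic, these isometries are all equal, and their common value belongs to $\W_n$.
\end{proof}

\begin{prop}\label{prop:induction}
If $x\sim y$ lie in cells, then $\iota x=y$ for some $\iota\in\C_\infty$.
\end{prop}

\begin{proof}
There are finitely many congruences between two cells, so it suffices to prove \eqref{eq:Pn} for all $n$. The case $n=0$ is Proposition~\ref{prop:cells}. Assume \eqref{eq:Pn}, and fix cells $C\subset M$ and $C'\subset M'$.

Call a bounded Borel function $h$ on the walls \emph{invariant} if $h\circ\omega=h$ for all $\omega\in\W_n$. Let $f_h(x)$ be the expected value of $h$ at the point where Brownian motion started at $x$ leaves its cell. The function $f_h$ is harmonic in each cell. On each facet, the exit law is dominated by that of a half-space, so the exit point is almost surely generic. By Proposition~\ref{prop:walls} and Lemmas~\ref{lem:cond} and~\ref{lem:wallstep}, any matching from a point of $C\times C'$ satisfies $h(X_\tau)=h(Y_\tau)$. Therefore
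\begin{equation}\label{eq:fh}
f_h(x)=f_h(y)\qquad\text{whenever $h$ is invariant, $(x,y)\in C\times C'$ and $x\sim y$.}
\end{equation}

Let $\iota:C\to C'$ be a congruence outside $\C_{n+1}$. On some facet $F$, it induces an isometry $\omega:W\to W'$ outside $\W_n$. Only finitely many elements of $\W_n$ map $W$ to $W'$, and each agrees with $\omega$ on at most a proper affine subspace. So there is a nonempty open set $D\subset W$ such that $\omega D$ is disjoint from all their images of $D$.

Let $h$ be the indicator of the union of the images of $D$ under all elements of $\W_n$ with domain $W$. It is invariant, equals $1$ on $D$, and vanishes on $\omega D$. As $x\in C$ tends to a point of $F$ representing a point of $D$, we have $f_h(x)\to1$ and $f_h(\iota x)\to0$. Thus $f_h-f_h\circ\iota$ is a nonzero harmonic function on $C$, and its zero set $N_\iota$ is null.

Let $N$ be the union of the finitely many sets $N_\iota$. Suppose $x\in C\setminus N$, $y\in C'$ and $x\sim y$. By Proposition~\ref{prop:cells}, some congruence maps $x$ to $y$, and by \eqref{eq:fh} it must belong to $\C_{n+1}$. Lemma~\ref{lem:null} removes the restriction $x\notin N$ and completes the induction.
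\end{proof}

\begin{lemma}\label{lem:extend}
Let $\iota:C\to C'$ belong to $\C_\infty$, with $C\subset M$ and $C'\subset M'$. For any lifts $\tilde C$ and $\tilde C'$ of the two cells, the corresponding congruence $\tilde C\to\tilde C'$ extends to an isometry $\tilde M\to\tilde M'$.
\end{lemma}

\begin{proof}
Suppose $\iota$ takes a page $a$ of $W$ to a page $a'$ of $W'$ and induces $\omega$. For every $n$, there is a bijection of the pages realized by congruences in $\C_n$ inducing $\omega$. There are finitely many choices, so one of them is realized in $\C_\infty$.

We can arrange that it uses $\iota$ on the page $a$. A congruence between two given pages is determined by the isometry it induces, so there is nothing to do if $a\mapsto a'$. Otherwise $a\mapsto b'$ through some $\iota_1$, and $b\mapsto a'$ through some $\iota_2$. Replace these by $a\mapsto a'$ through $\iota$, and $b\mapsto b'$ through $\iota_1\iota^{-1}\iota_2$. The last map lies in $\C_\infty$ and induces $\omega$.

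Hence the congruence $\tilde C\to\tilde C'$ extends across each adjacent wall, bijectively on the other pages, by lifts of elements of $\C_\infty$. Repeat this for each new cell and each of its remaining facets. The cells and walls of both covers form trees, so each is reached exactly once. The resulting bijection respects the gluing and is a congruence on each cell, so it is an isometry.
\end{proof}

\begin{thm}\label{thm:main}
Let $M,M'$ be branched complexes, $x\in M$, $y\in M'$, and $k,k'\ge0$. Then
$$\F^{M,x}\otimes\B^k\cong\F^{M',y}\otimes\B^{k'}$$
if and only if $k=k'$ and some isometry $\tilde M\to\tilde M'$ takes $\tilde x$ to $\tilde y$. In particular, \eqref{eq:main} holds.
\end{thm}

\begin{proof}
Sufficiency follows from \eqref{eq:lift}. Conversely, suppose $x\sim y$. If the two points lie in cells, Propositions~\ref{prop:walls} and~\ref{prop:cells} give $d=d'$ and $k=k'$. The isometry is then provided by Proposition~\ref{prop:induction} and Lemma~\ref{lem:extend}.

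Otherwise both points lie on walls. For small $q>0$, a matching provides pairs $X_q\sim Y_q$ in cells, arbitrarily close to $x$ and $y$. So again $d=d'$ and $k=k'$. By Proposition~\ref{prop:induction} and \eqref{eq:gap}, some element of $\C_\infty$ takes a page at $x$ to a page at $y$, and $x$ to $y$. Apply Lemma~\ref{lem:extend} to the lifts of these pages at $\tilde x$ and $\tilde y$.
\end{proof}

\begin{remark}
Some hypothesis on branching is needed when $d\ge2$. Reflecting Brownian motion in $[0,1]$ generates the same filtration as the Brownian motion driving it. Hence $S_3\times[0,1]$ and $S_3\times\R$ have isomorphic filtrations.
\end{remark}

In dimension one, a single branch point is enough. Consider connected, locally finite metric graphs with at least one edge, allowing loops, multiple edges and half-lines. Brownian motion has equal weights at each vertex, so that it reflects at the leaves, and we still assume that its lifetime is infinite.

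\begin{thm}\label{thm:graphs}
Let $M,M'$ be two such graphs. If neither has a vertex of degree at least three, then $\F^{M,x}\cong\F^{M',y}\cong\B^1$. In all other cases \eqref{eq:main} holds.
\end{thm}

\begin{proof}
A graph without such a vertex is a line, a half-line, an interval or a circle, and its filtration is generated by the driving Brownian motion. Suppose exactly one of the graphs has such a vertex. Then the universal covers are not isometric. Nor is there a matching, by Lemma~\ref{lem:cond} at the hitting time of that vertex and Lemma~\ref{lem:spider}.

Suppose both graphs have such a vertex. Erase the vertices of degree two, and take those of degree at least three as the walls. The only new cells are the pendant edges $(0,\ell]$, which have one facet and a reflecting end. In such a cell, the process generates the filtration of its driving Brownian motion. So the conclusions of Proposition~\ref{prop:walls} about walls and exit times are unchanged.

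We check Proposition~\ref{prop:cells}. The law of $\tau$ determines the distance $\delta$ to the walls, because \eqref{eq:bounds} holds with $p=2$. Moreover $\EE[\tau]=\delta(2\ell-\delta)$ in both $(0,2\ell)$ and $(0,\ell]$, and $\EE[\tau]=\infty$ in a half-line. So we only have to exclude a matching that starts in $(0,\ell]$ and $(0,2\ell)$. In such a matching the two distances to the walls agree until time $\tau$, and with positive probability they reach $\ell$ before $\tau$. By Lemma~\ref{lem:cond}, there is then a matching from the leaf and the midpoint. For a positive time, its components are book Brownian motions with one and two pages and the same radial part $\ell-\delta$. This contradicts Lemma~\ref{lem:book}.

The preceding arguments of this section now apply without change, the functions $f_h$ being constant on pendant edges.
\end{proof}

\section{Rigidity and Stationary Filtrations}

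In this section $k=k'=0$.

\begin{definition}
A branched complex $M$ is asymmetric if no isometry of $\tilde M$ onto itself has a fixed point, except the identity.
\end{definition}

For example, a finite simple graph with minimal degree at least three and distinct edge lengths is asymmetric. Indeed, an isometry of the covering tree that fixes a vertex fixes the adjacent edges, and hence everything. An isometry cannot reverse an edge, since the two endpoints carry different sets of lengths.

For $a\in\tilde M$ and $b\in\tilde M'$, there is $r>0$ such that
\begin{equation}\label{eq:discrete}
\text{every isometry $\Psi:\tilde M\to\tilde M'$ with $\operatorname{dist}(\Psi a,b)<r$ satisfies $\Psi a=b$.}
\end{equation}
To see this, fix a cell whose closure contains $a$. If $\Psi a$ is near $b$, then $\Psi$ maps this cell to one of finitely many cells, by one of finitely many congruences. So $\Psi a$ has finitely many possible values near $b$.

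\subsection{Uniqueness of the isomorphism}

\begin{thm}\label{thm:rigid}
Let $M$ be asymmetric, and let $(X,Y)$ be a matching from $(x,y)\in M\times M'$. Let $\tilde X,\tilde Y$ be the lifts starting at $\tilde x,\tilde y$. Then $\tilde Y=\Psi(\tilde X)$ almost surely, where $\Psi$ is the unique isometry taking $\tilde x$ to $\tilde y$. In particular, the only automorphism of $\F^{M,x}$ is the identity.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:cond} and Theorem~\ref{thm:main}, almost surely for each $q\ge0$ there is an isometry $\Psi_q$ with $\Psi_q\tilde X_q=\tilde Y_q$. Fix such a path and a real $t\ge0$. We have
$$\operatorname{dist}(\Psi_q\tilde X_t,\tilde Y_t)\le\operatorname{dist}(\tilde X_t,\tilde X_q)+\operatorname{dist}(\tilde Y_q,\tilde Y_t).$$
By \eqref{eq:discrete}, it follows that $\Psi_q\tilde X_t=\tilde Y_t$ for all $q$ in a neighborhood of $t$. By asymmetry, these $\Psi_q$ are all equal. Since $[0,\infty)$ is connected, $\Psi_q=\Psi_0=\Psi$ for every $q$.

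An automorphism of $\F^{M,x}$ sends $X$ to a process $Y$ such that $(X,Y)$ is a matching from $(x,x)$. Then $\Psi$ is the identity, so $Y=X$.
\end{proof}

\begin{remark}
A Brownian filtration has many automorphisms, for instance $B\mapsto\int\varepsilon(s)\,dB_s$ for any deterministic Borel function $\varepsilon$ with values $\pm1$. Theorem~\ref{thm:rigid} shows that none of this freedom survives on an asymmetric complex, although the process is an ordinary Brownian motion during each visit to a cell.
\end{remark}

\subsection{Recovering the complex}

Call $M$ \emph{finite} if it has finitely many cells and they are bounded. Then it carries a stationary Brownian motion $(X_t)_{t\in\R}$, whose marginal law is the normalized volume. Denote its natural filtration by $\F^M$. There is no longer an initial point from which to lift a path. The lift to a finite cover therefore contains extra randomness, much as in Tsirelson's equation \cite{Tsi75}, and this distinguishes a complex from its covers.

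\begin{thm}\label{thm:stat}
Let $M$ and $M'$ be finite branched complexes, with $M$ asymmetric. Then $\F^M\cong\F^{M'}$ if and only if $M$ and $M'$ are isometric.
\end{thm}

\begin{proof}
Sufficiency is clear. Suppose that stationary Brownian motions $X$ on $M$ and $Y$ on $M'$ generate the same filtration $(\F_t)_{t\in\R}$. The proof of Lemma~\ref{lem:cond} gives $X_q\sim Y_q$ almost surely for all $q$. By Theorem~\ref{thm:main}, we may identify $\tilde M'$ with $\tilde M$.

The isometry group $\Gamma$ of $\tilde M$ acts freely, and its orbits are discrete by \eqref{eq:discrete}. So $M$ and $M'$ are covering spaces of $\tilde M/\Gamma$. They have finitely many sheets, because there are finitely many cells and congruences. By Theorem~\ref{thm:main}, the set
$$N=\{(x,y)\in M\times M':x\sim y\}$$
is their fiber product. It is closed in $M\times M'$, and it has finitely many components $N_c$, each a finite cover of both $M$ and $M'$. Let $n_c$ be the degree of $N_c$ over $M$.

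By continuity, the path $Z=(X,Y)$ stays in one component of $N$. Let $p_c$ be the probability that this component is $N_c$. Being an adapted lift of $X$, the process $Z$ is a Brownian motion on $N$. Denote its semigroup by $(P_t)$.

The law of $Z_t$ projects to the normalized volume of $M$, so it has a density $f_t\le1/\operatorname{vol}(M)$. Let $\phi\in L^2(N)$ have integral zero on each component. By symmetry, irreducibility on the components and the spectral theorem, $P_t\phi\to0$ in $L^2$ as $t\to\infty$. Hence
$$\langle f_t,\phi\rangle=\langle f_s,P_{t-s}\phi\rangle\longrightarrow0\qquad\text{as }s\to-\infty,$$
and $f_t$ is constant on each component. Given $X_s$, the point $Z_s$ therefore equals each of the $n_c$ preimages of $X_s$ in $N_c$ with probability $p_c/n_c$.

Fix $s<0$. Since $X$ is Markov with respect to $(\F_t)$, these probabilities do not change if we condition on $(X_t)_{s\le t\le0}$. Lifting this path gives a bijection between the fibers over $X_s$ and $X_0$. So the largest atom of the conditional law of $Z_0$ given $(X_t)_{s\le t\le0}$ has mass
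$$\max_c\frac{p_c}{n_c},$$
which does not depend on $s$. On the other hand, $Z_0$ lies in the finite fiber over $X_0$ and is a function of $(X_t)_{t\le0}$. By martingale convergence, this mass tends to $1$ as $s\to-\infty$. Hence $p_c=n_c=1$ for some $c$.

The same argument with $Y$ in place of $X$ shows that this component also has degree one over $M'$. Its two projections are then isometries, and so $M$ is isometric to $M'$.
\end{proof}

\end{document}
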